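\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\G}{\mathbb G}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bp}{\mathbf p}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\Ein}{\operatorname{Ein}}
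\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$\ \emph{#1}}

\begin{document}

\title[Gluing small black holes along inspirals]{Gluing small black holes along inspirals:\\ formal solutions on the radiation reaction time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct metrics which describe a black hole of mass $\eps$ orbiting a slowly rotating Kerr--de~Sitter black hole for a time of order $\eps^{-1}$, and which solve the Einstein vacuum equations modulo $\cO(\eps^\infty)$ errors, uniformly on this time interval. The initial orbit may be any stable bound equatorial orbit, circular or eccentric. Its energy and angular momentum change by amounts of order one, and we prove that they obey the flux balance law of adiabatic self-force theory. When the large black hole does not rotate, the energy flux is strictly positive, so the orbit decays. Earlier black hole gluing theorems reach only times of order one.

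The metric and the equation of motion of the small black hole are constructed together, as objects on a compact space of orbits. We do not correct our solutions to exact ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda>0$. The Einstein vacuum equations for a Lorentzian metric $g$ in $3+1$ dimensions are
\begin{equation}\label{EqE}
 P(g):=\Ein(g)+\Lambda g=0.
\end{equation}
We study the two-body problem for \eqref{EqE} when one black hole has mass of order $1$ and the other has mass $\eps\ll1$. To leading order, the light black hole follows a geodesic. If this geodesic is bound, gravitational radiation is expected to make the orbit decay over $\sim\eps^{-1}$ revolutions. This process is an \emph{extreme mass ratio inspiral}. We construct it to infinite order in $\eps$.

Let $g_{b_0}$, $b_0=(\fm_0,\fa_0)$, be a slowly rotating Kerr--de~Sitter metric on $M=\R_{t_*}\times X$, where $X$ extends a little beyond the event horizon and the cosmological horizon. Stable bound orbits exist when $\Lambda\fm_0^2$ is small. We fix a compact set $\cQ$ of initial conditions of such orbits in the equatorial plane (see \S\ref{SsKdS}), and write $E$ and $J$ for energy and angular momentum per unit mass. A unit point mass on such an orbit generates a linearized gravitational field which has the periodicity of the orbit and is smooth across both future horizons. Let $\cF=(\cF_E,\cF_J)$ be the mean rates at which this field carries energy and angular momentum through the horizons. We show in \S\ref{SRad} that $\cF$ is a well-defined smooth function of $(E,J)$.

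\begin{thm}[Main result, rough version]\label{ThmI}
Let $(E(\tau),J(\tau))$, $0\le\tau\le\tau_0$, be a solution of
\begin{equation}\label{EqBal}
 \frac{\dd}{\dd\tau}(E,J)=-\cF(E,J)
\end{equation}
whose values belong to orbits in the interior of $\cQ$. Then for all small $\eps>0$ there exist a timelike curve $\cC_\eps\subset M$, coordinates $(t,x)$ on a tube of fixed radius around $\cC_\eps=\{x=0\}$, and a smooth Lorentzian metric $g_\eps$ on
\[
 M_\eps=\{0\le t_*\le\tau_0/\eps\}\setminus\{|x|<2\eps(1-\eps^{1/2})\}
\]
so that the following statements hold uniformly on $M_\eps$. Here $r=|x|$ in the tube, and $r\sim1$ outside it.
\begin{enumerate}
\item $P(g_\eps)=\cO(\eps^N)$ for every $N$, together with all derivatives.
\item $g_\eps=g_{b_0}+\cO(\eps/r)$.
\item In the tube, $g_\eps=-\dd t^2+\dd x^2+\frac{2\eps}{r}(\dd t+\dd r)^2+\cO(r^2)$.
\item The curve $\cC_\eps$ has acceleration $\cO(\eps)$ with respect to $g_{b_0}$. Its energy and angular momentum at time $t_*$ are $(E,J)(\eps t_*)+o(1)$.
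\end{enumerate}
The bounds in \textup{(2)} and \textup{(3)} persist under any number of derivatives $r\pa$.
\end{thm}

The metric displayed in (3) is the Schwarzschild metric of mass $\eps$, and the excised tube lies inside its horizon. Thus $g_\eps$ describes two black holes. The next result shows that they do spiral towards each other.

\begin{thm}[Decay of the orbit]\label{ThmPos}
If $\fa_0=0$, then $\cF_E>0$ on $\cQ$, and \eqref{EqBal} preserves circular orbits. In particular, Theorem~\ref{ThmI} describes the inspiral from any stable circular orbit down to any smaller one.
\end{thm}

Behind Theorem~\ref{ThmI} is a stronger statement, Theorem~\ref{ThmG}. It provides an autonomous equation of motion for the orbit, the two masses and the two spins, which is consistent with \eqref{EqE} to all orders in $\eps$.

\subsection{Context}

Hintz \cite{HID} glued small black holes into initial data sets, with inspirals as the motivating application, and conjectured that suitable glued data evolve along geodesics. He proved this in a series of three papers. The first \cite{HI} constructs solutions modulo $\cO(\eps^\infty)$, and the other two \cite{HII,HIII} correct them to exact solutions. These results allow general backgrounds and any subextremal spin of the small black hole. They hold on $\eps$-independent compact sets, where radiation changes the orbit only by $\cO(\eps)$. The introductions of \cite{HI,HIII} point out that inspirals lie beyond their reach. Theorem~\ref{ThmI} is a counterpart of \cite{HI} on the inspiral time scale.

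In the physics literature, the motion of a small body is computed by matched asymptotic expansions \cite{DE,MST,QW,GW}; see \cite{BP} for a review. Inspirals are treated with self-consistent \cite{Pound} or two-timescale expansions \cite{HF,MP,PW}, and the balance law \eqref{EqBal} goes back to \cite{Gal,QW2,Mino}. For horizon fluxes in this setting see \cite{HH,Ser}. These works assume the form of the expansion and derive its first few orders. To our knowledge, it had not been proved that the construction can be completed to all orders, with a horizon for each body and with errors that are uniform over the inspiral.

We use two ideas from these sources. From \cite{HF,MP,PW} we take the idea of letting the metric depend on time only through a point of the orbital phase space. From \cite{HID,HI} we take the alternation between two model problems. The use of the Bianchi identity in place of a fixed gauge, and the modulation of the small black hole, are also from \cite{HI}.

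\subsection{Gluing over the space of orbits}

An expansion around a fixed geodesic has coefficients which grow in time, and it is useless at $t\sim\eps^{-1}$. We therefore remove time from the problem. Let $\cP$ be a compact set of orbital states, masses and spins. We look for a family of tensors $g(\bp,x)$, $\bp\in\cP$, and a vector field $V$ on $\cP$, so that \eqref{EqE} holds when $\pa_t$ is replaced by $V$. Every integral curve of $V$ then gives a spacetime, with bounds that do not depend on the length of the curve. There are three steps.
\begin{enumerate}
\item Near the small black hole, we solve stationary equations on Schwarzschild. Their obstructions determine the rates of change of its mass and spin (\S\ref{SsIn}).
\item On Kerr--de~Sitter, we integrate the response to the source over the entire past of the orbit. The integral converges smoothly on $\cP$, because linearized gravity decays exponentially modulo gauge and parameter changes, while nearby orbits separate only polynomially. The parameter changes, and the acceleration which the solution imparts to the worldline, are absorbed into $V$ (\S\ref{SsOut}). No Fourier series, and hence no small divisors, appear.
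\item Conservation laws show that the masses and spins hardly change during a time $\sim\eps^{-1}$, and that $(E,J)$ obeys \eqref{EqBal} (\S\ref{SRad}).
\end{enumerate}

\subsection{Outlook: true solutions}

We expect that $g_\eps$ differs by $\cO(\eps^\infty)$ from an exact solution on $M_\eps$. \emph{We do not prove this.} It would require polynomial bounds in $\eps^{-1}$ for the linearized equations on $M_\eps$, at all frequencies. In particular one would have to control waves which travel back and forth between the two black holes for a time $\sim\eps^{-1}$. The final plunge is also not treated here.

\subsection*{Outline of the paper}
In \S\ref{SB} we collect facts about the two model spacetimes. In \S\ref{ST} we introduce the total gluing space. The linearized problems are solved in \S\ref{SL}, and the formal solution is constructed in \S\ref{SG}. Theorems~\ref{ThmI} and \ref{ThmPos} are proved in \S\ref{SRad}.

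\section{Geometric and analytic background}\label{SB}

All tensors in this paper are invariant under the reflection in the equatorial plane. Our linear problems commute with this reflection, so their solutions can be symmetrized; we do this without comment. A symmetric 2-tensor is \emph{conserved} if it is divergence-free.

\subsection{The large black hole}\label{SsKdS}

Let $X=[\varrho_1,\varrho_2]_\varrho\times\Sph^2$. For $b=(\fm,\fa)$ near $b_0$, let $g_b$ be the smooth family of Kerr--de~Sitter metrics on $M=\R_{t_*}\times X$ from \cite{HV}. The level sets of $t_*$ are spacelike. The two components of $\pa M$ are spacelike and lie beyond the future horizons $\varrho=\varrho_\pm$. The group $\G=\R_{t_*}\times\Sph^1_\phi$ acts by isometries. Put
\[
 \bar g=g_{b_0},\qquad L=D_{\bar g}P,\qquad g'(\dot b)=\pa_s g_{b_0+s\dot b}|_{s=0}.
\]

\begin{thm}[Linear stability; {\cite[Theorem~1.2 and \S10]{HV}}]\label{ThmLS}
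If $|\fa_0|$ is small, there exists $c>0$ so that every smooth solution of $Lh=0$ on $\{t_*\ge t_0\}$ has the form $h=g'(\dot b)+\cL_\xi\bar g+\tilde h$, where $\xi$ is smooth and all derivatives of $\tilde h$ are $\cO(e^{-ct_*})$.
\end{thm}

Modulo $\G$, a future unit timelike vector in the equatorial plane is determined by $q=(\varrho,p_\varrho,J)$. For fixed $J$, the geodesic flow moves $q$ along the level curves of $E(\varrho,p_\varrho,J)$. Fix a compact interval of values of $J$ on which $E$ has a smooth family of nondegenerate local minima; these are stable circular orbits. Let $\cQ$ be the union of the closed discs $\{E\le E_1(J)\}$ around these minima, where $E_1$ is smooth and the discs contain no other critical points. Then $\cQ$ is compact, contractible and invariant. The flow on $\cQ$ is periodic with a smooth period, which at a circular orbit is the epicyclic period. Since $|\fa_0|$ is small, $E>0$ on $\cQ$.

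\subsection{The small black hole}

Let $\eta=-\dd t^2+\dd x^2$ and $r=|x|$. Let $\hat g_{\hat b}$, $\hat b=(m,s)$, be the Kerr metric in ingoing Kerr--Schild form, with mass $m$ and specific angular momentum $s$ about the $x^3$-axis. With $v=t+r$ and $\mu=1-2m/r$,
\[
 \hat g_{(m,0)}=\eta+\frac{2m}{r}\dd v^2=-\mu\,\dd v^2+2\,\dd v\,\dd r+r^2g_{\Sph^2}.
\]
Put $\hat g=\hat g_{(1,0)}$ and $\hat L=D_{\hat g}\Ein$, and let $\hat g'(\dot b)$ be the linearized Kerr family at $\hat g$. We write $\hat S^\beta$ for the space of smooth stationary tensors on $\{r\ge2\}$ whose components satisfy $|\pa_x^\gamma u|\lesssim r^{\beta-|\gamma|}$ for all $\gamma$.

\begin{thm}[Stationary perturbations; \cite{RW,Zer}, {\cite[Theorem~8.1]{HHV}}]\label{ThmRW}
Let $u\in\hat S^{-1}$ be of a single spherical harmonic type, and suppose that it extends to a smooth solution of $\hat Lu=0$ slightly beyond $r=2$. Then $u=\hat g'(\dot b)+\cL_\xi\hat g$, where $\xi\in\hat S^\beta$ for some $\beta$.
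\end{thm}

\begin{lemma}[Tidal field]\label{LemTid}
Let $\sQ$ be a stationary tensor with components quadratic in $x$ and $D_\eta\Ein(\sQ)=-\Lambda\eta$. There is a stationary tensor $\hat\sQ$ on $\{r>0\}$, depending smoothly on $\sQ$ and $m$, so that
\[
 D_{\hat g_{(m,0)}}\Ein(\hat\sQ)=-\Lambda\hat g_{(m,0)}.
\]
The components of $\hat\sQ-\sQ$ have the form $mr\,a(m/r,x/r)$ with $a$ smooth.
\end{lemma}

\begin{proof}
The linearized curvature of $\sQ$ is constant. It is determined by $\Lambda$ and two trace-free symmetric matrices $\mathsf E,\mathsf B$. Let $t_s$ be static time, so $\mu\,\dd t_s=\mu\,\dd v-\dd r$. The static quadrupole perturbations \cite{RW,BiP} and the Schwarzschild--de~Sitter family give the solution
\[
 u_m=-\mathsf E_{ij}x^ix^j\bigl(\mu^2\dd t_s^2+\dd r^2+(r^2-2m^2)g_{\Sph^2}\bigr)+\tfrac43\mu\,\varepsilon_{ijk}x^j\mathsf B_{kl}x^l\,\dd t_s\,\dd x^i-\tfrac\Lambda3r^2\dd v^2 .
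\]
The tensors $u_0$ and $\sQ$ have the same linearized curvature in $r>0$, so $\sQ-u_0=\cL_\xi\eta$. Normalize $\xi$ so that it vanishes at $r=0$ with its first derivatives. By uniqueness, $\xi$ is then stationary and homogeneous of degree $3$. Take $\hat\sQ=u_m+\cL_\xi\hat g_{(m,0)}$.
\end{proof}

\subsection{Charges and the divergence equation}\label{SsCh}

The following applies to $\bar g$, and equally to $\hat g$ with its group of time translations and rotations about the $x^3$-axis. Fix a cylinder of constant radius, and a radial cutoff $\chi$ which equals $1$ near it. For a tensor $w$ and $Y\in\Lie\G$, the current $L(\chi w)(Y,\cdot)$ is divergence-free. Let $Q_Y(w)$ be its flux through the part of a time slice outside the cylinder; this is the charge of \cite{AD}. Up to orientation,
\begin{equation}\label{EqCh}
 \frac{\dd}{\dd t_*}Q_Y(w)=\text{flux of $(Lw)(Y,\cdot)$ through the cylinder, per unit time}.
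\end{equation}
So this flux vanishes if $w$ is $\G$-invariant. It has mean zero if $w$ is \emph{periodic}, that is, invariant under an element of $\G$ which shifts time. For solutions of $Lw=0$ the charges do not depend on the radius, and they vanish on Lie derivatives of the metric. When $\fa_0=0$, the charges of $g'(\dot b)$ are nonzero multiples of the linearized mass and angular momentum. Hence
\begin{equation}\label{EqNd}
 \dot b\mapsto Q(g'(\dot b))\in(\Lie\G)^*\quad\text{is an isomorphism}
\end{equation}
for small $|\fa_0|$, and likewise for $\hat g$.

\begin{lemma}[Divergence equation]\label{LemDiv}
\begin{enumerate}
\item $\dv_{\hat g}$ has a linear right inverse which is bounded $\hat S^{\beta-3}\to\hat S^{\beta-2}$ for all $\beta>0$ simultaneously.
\item $\dv_{\bar g}$ has a continuous linear right inverse on smooth tensors on $M$ which commutes with $\G$ and enlarges supports by a bounded amount in $t_*$.
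\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be a nowhere vanishing geodesic vector field, and let $y=N\otimes\zeta+\zeta\otimes N$. Then
\[
 \dv y=\nabla_N\zeta+(\dv N)\zeta+\nabla_\zeta N+(\dv\zeta)N.
\]
Modulo $N$, prescribing $\dv y$ is a transport equation for $\zeta$ modulo $N$. Adding $\varphi N$ to $\zeta$ adds $2\dv(\varphi N)N$ to $\dv y$, so the last component is a transport equation as well.

For (1), take $N=\pa_r$ in the coordinates $(v,r,\theta^A)$. The three transport operators are $r^{-2}\pa_rr^2$ on $y^{rv}$, $r^{-3}\pa_rr^3$ on $ry^{rA}$, and $r^{-2}\pa_rr^2$ on $y^{rr}$. The first two unknowns enter the third equation through operators which lower the order by one. Integrate from $r=2$.

For (2), split the source into a piece supported in $\varrho<\varrho_+$ and a piece supported in $\varrho>\varrho_-$. For the first, integrate along the ingoing principal null geodesics towards $\varrho_1$. For the second, integrate along the outgoing ones towards $\varrho_2$.
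\end{proof}

\section{Geometry and analysis on the total gluing space}\label{ST}

\subsection{Co-moving coordinates}

For $q\in\cQ$ and $b$ near $b_0$, let $\gamma=\gamma_{q,b}$ be the unit speed geodesic of $g_b$ with initial condition $q$ at $t_*=\phi=0$. Write $\dot\gamma(t)=\fg(t)_*\dot\gamma_{q(t),b}(0)$ with $\fg(t)\in\G$. Then
\[
 \dot q=V_\circ(q,b),\qquad \dot\fg=K_\circ(q,b)\in\Lie\G.
\]
Complete $e_0=\dot\gamma$ to an orthonormal frame, with $e_1$ along the projection of $\nabla\varrho$ and $e_3$ normal to the equatorial plane. Let $(t,x)\mapsto\exp_{\gamma(t)}(x^ie_i)$ be the associated Fermi coordinates.

We extend $t$ to $M$ by interpolating it with the function of $t_*$ which equals proper time on $\gamma$. The two functions differ by $\cO(r)$, and both have positive $\pa_{t_*}$-derivative near $\gamma$ since $E>0$. If the cutoff $\chi(r)$ has small support and $|r\chi'|$ is small, the extension therefore satisfies $\pa_{t_*}t>0$. So $\{t=0\}$ is a graph over $X$.

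Fix a chart $x$ around an equatorial point $0\in X$. Since $\cQ$ is contractible, isotopy extension gives diffeomorphisms $\psi_{q,b}\colon X\to\{t=0\}$, smooth in $(q,b)$ and compatible with the reflection, which agree with the Fermi chart near $x=0$. Then
\begin{equation}\label{EqPsi}
 \Psi(t,x)=\fg(t)\,\psi_{q(t),b}(x)
\end{equation}
is a diffeomorphism, and $\Psi^*g_b=g_\circ(q(t),b,x)$ for a smooth tensor $g_\circ$. We extend $r=|x|$ to a smooth positive function on $X\setminus\{0\}$. From now on, $\chi$ is a fixed cutoff supported in the Fermi chart and equal to $1$ near $x=0$.

A superscript $\omega$ denotes the result of replacing $\dd x$ by $\dd x+\omega\,(-x^2,x^1,0)\,\dd t$. For any function $\omega(t)$, the metrics $\eta^\omega$ and $\hat g_{\hat b}^\omega$ are the pullbacks of $\eta$ and $\hat g_{\hat b}$ under a time-dependent rotation. The standard expansion in Fermi coordinates reads
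\begin{equation}\label{EqFermi}
 g_\circ=\eta^\omega+\sQ+\cO(r^3).
\end{equation}
Here $\omega=\omega(q,b)$ is the angular velocity of the frame, and $\sQ=\sQ(q,b)$ is as in Lemma~\ref{LemTid}.

\subsection{Families and function spaces}

Put
\[
 \kappa=\eps^{1/4},\qquad \alpha=\tfrac54,\qquad\text{so that }\eps^\alpha=\eps\kappa.
\]
The parameter space is $\cP=\cQ\times[-1,1]^4$, with points $\bp=(q,p)$. We set
\[
 b=b_0+\kappa(p_1,p_2),\qquad \hat b=(\eps,0)+\eps\kappa(p_3,p_4).
\]
The components of a vector field $V$ on $\cP$ are always taken in the unscaled coordinates $(q,b,\hat b)$, and are denoted $V^q,V^b,V^{\hat b}$. We regard $V_\circ$ as a vector field on $\cP$ with $V_\circ^b=V_\circ^{\hat b}=0$.

A \emph{family} is a tensor on $\R_t\times X$ whose components are functions of $(\bp,x)$. For a family of metrics $g$, define $P(g,V)$ by the coordinate expression of $P(g)$, with $\pa_t$ replaced by $V$. Define $\dv_{g,V}$ similarly. If $\bp(t)$ is an integral curve of $V$, then $P(g,V)(\bp(t),x)$ is the value of $P$ on the metric $g(\bp(t),x)$. Consequently,
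\begin{equation}\label{EqBi}
 \dv_{g,V}P(g,V)=0,\qquad P(g_\circ,V_\circ)=0.
\end{equation}

More generally, let $V$ be near $V_\circ$ and let $K\colon\cP\to\Lie\G$ be near $K_\circ$. Define $\Psi$ by \eqref{EqPsi}, now with $\dot\bp=V$, $\dot\fg=K$ and $b=b(t)$. The metric $\Psi^*g_{b(t)}$ is again given by a family, which we denote $G(V,K)$. Its value at $\bp$ is a polynomial in $V(\bp)$ and $K(\bp)$, and $G(V_\circ,K_\circ)=g_\circ$.

\begin{definition}[Function spaces]
The space $S$ consists of all $\eps$-dependent smooth families on $\cP\times\{x\in X\colon r\ge2\eps\}$ which are bounded, uniformly for small $\eps$, after applying any number of the derivatives $r\pa_x,\pa_q,\pa_p$. No regularity in $\eps$ is required. We use the same letter for functions of $\bp$ alone, and we put $r^\infty S=\bigcap_Nr^NS$.
\end{definition}

For weights $a,a'$ which are products of powers of $\eps$ and $r$, we have $(a+a')S=aS+a'S$. We often use $\eps\lesssim r\lesssim1$.

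\begin{definition}[Admissible pairs]
Let
\[
 g^{(0)}=g_\circ+\chi\cdot\bigl(\hat g_{\hat b}^\omega-\eta^\omega+\hat\sQ-\sQ\bigr).
\]
For $0<\delta=\delta(\eps)\le\eps$, a \emph{$\delta$-increment} is a pair $(u,v)$ of a family and a vector field with
\[
 u\in\delta rS,\qquad v^q,v^b\in\delta S,\qquad v^{\hat b}\in\delta\eps^\alpha S.
\]
A pair $(g,V)$ is \emph{admissible} if $(g-g^{(0)},V-V_\circ)$ is an $\eps$-increment.
\end{definition}

Write $g_0$ and $V_0$ for $g_\circ$ and $V_\circ$ at $b=b_0$, and put $\hat g_\eps=\hat g_{(\eps,0)}$. For admissible $(g,V)$, the operator $V$ preserves $S$, and $V-V_0$ maps $S\to\kappa S$. By \eqref{EqFermi} and Lemma~\ref{LemTid},
\begin{equation}\label{EqAdm}
\begin{gathered}
 g-\hat g_{\hat b}^\omega\in r^2S,\qquad g-\hat g_\eps\in(r+\kappa)S\qquad\text{near }x=0,\\
 g-g_0\in(\kappa r+\eps/r)S,\qquad Vg-V_\circ g_\circ\in\eps S,\qquad Vg\in rS.
\end{gathered}
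\end{equation}
For a $\delta$-increment, $v$ maps $S\to\delta\kappa^{-1}S$, and
\begin{equation}\label{EqVg}
 vg\in\delta(r+\eps^\alpha/r)S.
\end{equation}
To check these statements, note that $\pa_qg_\circ,\pa_bg_\circ\in rS$, that $\pa_\omega(\hat g_{\hat b}^\omega-\eta^\omega)\in\eps S$, and that $\pa_{\hat b}\hat g_{\hat b}^\omega\in r^{-1}S$.

\begin{lemma}[Naive gluing]\label{LemNaive}
$P(g^{(0)},V_\circ)\in\eps r^{\alpha-2}S$.
\end{lemma}

\begin{proof}
Away from $x=0$ the error lies in $\eps S$. Near $x=0$ we have $g_\circ=\eta^\omega+\sQ+\sQ_3$ and $g^{(0)}=\hat g_{\hat b}^\omega+\hat\sQ+\sQ_3$, with $\sQ_3\in r^3S$. Expand $P(g^{(0)},V_\circ)$ around $\hat g_{\hat b}^\omega$, expand $0=P(g_\circ,V_\circ)$ around $\eta^\omega$, and subtract. Both base metrics are Ricci-flat along the flow of $V_\circ$. The difference therefore lies in $(\eps/r)S$.

Every term which is nonlinear in $\sQ,\hat\sQ,\sQ_3$, or which contains $\sQ_3$, a factor $\omega$, or a derivative along $V_\circ$, gains a factor $r$. So does $\Lambda(\hat\sQ-\sQ)$. Modulo $\eps S$, what remains is the stationary expression
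\[
 \bigl(D_{\hat g_{\hat b}}\Ein(\hat\sQ)+\Lambda\hat g_{\hat b}\bigr)-\bigl(D_\eta\Ein(\sQ)+\Lambda\eta\bigr).
\]
This vanishes for $s=0$ by Lemma~\ref{LemTid}, and its $s$-derivative lies in $\eps r^{-2}S$. Since $|s|\le\eps^\alpha\le r^\alpha$, it lies in $\eps r^{\alpha-2}S$.
\end{proof}

\section{The linearized Einstein equations}\label{SL}

\subsection{Stationary solutions on Schwarzschild}\label{SsIn}

The following result is closely related to the stationary theory in \cite{HI}. We give a direct proof of the version we need.

\begin{prop}[Solvability near the small black hole]\label{PropIn}
Let $\beta>1$, $\beta\notin\Z$. There is a bounded linear map $f\mapsto(u,\dot b)$ from the conserved elements of $\hat S^{\beta-2}$ to $\hat S^\beta\times\R^2$ so that
\[
 \hat L\bigl(u+t\,\hat g'(\dot b)\bigr)=f.
\]
\end{prop}

\begin{proof}
We use the coordinates $(v,r,\theta^A)$.

\step{Reduction at the horizon.} The tensor $\hat L(t\hat g'(\dot b))$ is conserved and lies in $\hat S^{-2}$. By \eqref{EqCh} and \eqref{EqNd}, we can choose $\dot b$ so that, after subtracting this tensor, the fluxes of $f(\pa_t,\cdot)$ and $f(\pa_\phi,\cdot)$ through $r=2$ vanish. The fluxes for the other two rotations vanish by reflection symmetry. So at $r=2$, the function $f_{vv}$ has mean zero, and the 1-form $f_{vA}$ is orthogonal to the Killing fields of $\Sph^2$.

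Consider $u=2a_A\,\dd\theta^A\dd v+(r-2)\varphi\,\dd v^2$ near $r=2$, where $a$ and $\varphi$ live on the sphere. To first order in $u$, the hypersurface $r=2$ remains null, with generator $\pa_v-a^A\pa_A$. Its expansion is $-\dv a$, and its shear is minus the trace-free part $\sigma(a)$ of the symmetric gradient of $a$. Its surface gravity is $\frac14-\frac12\varphi$ plus a term linear in $a$. The Raychaudhuri and Damour--Navier--Stokes equations \cite{GJ} give, at $r=2$,
\[
 (\hat Lu)_{vv}=-\tfrac14\dv a,\qquad (\hat Lu)_{vA}=-(\dv\sigma(a))_A+\pa_A\bigl(\tfrac12\varphi+\lambda(a)\bigr),
\]
with $\lambda$ linear. The operator $\dv\sigma$ preserves the Hodge decomposition, and it is invertible on coexact forms orthogonal to the Killing fields. We choose the exact part of $a$ to match $f_{vv}$, the coexact part of $a$ to match that of $f_{vA}$, and then $\varphi$ to match the rest. We may thus assume that $f_{vv}=f_{vA}=0$ at $r=2$.

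\step{Passage to an elliptic problem.} The current $f(\pa_v,\cdot)$ is divergence-free, and its $r$-component is $f_{vv}+\mu f_{vr}$. Hence $f_{vv}+\mu f_{vr}=\cO(\mu^2)$. It follows that $f$ lies in the module $\cK$ over $\cC^\infty([2,\infty)\times\Sph^2)$ generated by $\hat g$ and by symmetric products of $\mu\,\dd t_s$, $\dd r$ and 1-forms on $\Sph^2$.

The substitution $t_s=i\vartheta$, $\vartheta\in\R/8\pi\Z$, identifies the complexification of $\cK$ with the smooth $\pa_\vartheta$-invariant tensors on the Riemannian Schwarzschild manifold $\R^2\times\Sph^2$. It respects $\hat L$, the divergence, and the bilinear pairing $\int\langle f,u\rangle r^2\,\dd r\,\dd\theta$. Put $\cK^\beta=\cK\cap\hat S^\beta$, and let $Z$ be the space of conserved elements of $\cK^{\beta-2}$.

On invariant tensors, the Lichnerowicz Laplacian $\Delta_L$ and the Hodge Laplacian $\Delta$ on 1-forms are elliptic systems which are asymptotic to the componentwise Laplacian of $\R^3$. They are therefore Fredholm at noninteger weights \cite{LM}. Let $\mathsf G$ be trace reversal and $\Upsilon=\dv\mathsf G$. Then $\mathsf G\hat Lu=\frac12\Delta_Lu+\frac12\cL_{\Upsilon u}\hat g$ and $\Upsilon\Delta_L=\Delta\Upsilon$.

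Let $f\in Z$. If $f$ satisfies finitely many linear conditions, a generalized inverse gives $u\in\cK^\beta$ with $\frac12\Delta_Lu=\mathsf Gf$. Then $\Upsilon u$ lies in the finite-dimensional kernel of $\Delta$ on $\hat S^{\beta-1}$. So it vanishes once its pairings with finitely many compactly supported smooth forms vanish, and in that case $\hat Lu=f$. Thus $\hat L$ has a bounded right inverse on a subspace of $Z$ defined by finitely many conditions.

By duality, each of these conditions is the pairing of $f$ with a smooth tensor, whose image under $\Delta_L$ has compact support and which lies in the dual weighted space. Such a tensor lies in $\cK^{-1-\beta'}$, for any fixed $\beta'\in(\beta,\lceil\beta\rceil)$. It remains to show that any $w\in\cK^{-1-\beta'}$ which annihilates $\hat L\cK^\beta$ also annihilates $Z$.

\step{Triviality of the cokernel.} Since $\hat L$ is formally self-adjoint, $\hat Lw=0$. We may assume that $w$ has a single spherical harmonic type. After a change of gauge supported near $r=2$, it solves $\Delta_Lw=0$ there and is real analytic. So it extends slightly beyond the horizon, and Theorem~\ref{ThmRW} applies. The charges of $w$ vanish, as one sees by letting $r\to\infty$ and using $\beta'>1$. Hence $w=\cL_\xi\hat g$ by \eqref{EqNd}.

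Linearizing the invariant $|\mathrm{Riem}|^2=48r^{-6}$ gives $r^{-7}\xi^r=\cO(r^{-6-\beta'})$. Therefore $\xi^r\to0$ at infinity. If $\xi\in\hat S^\nu$ with $\nu\notin\Z$, then $\cL_\xi\eta\in\hat S^{\max(\nu-2,-1-\beta')}$. The second derivatives of $\xi$ are combinations of first derivatives of $\cL_\xi\eta$. So $\xi\in\hat S^{\max(\nu-1,-\beta')}$ modulo constants and rotations. Rotations and $\pa_t$ are Killing fields of $\hat g$ and can be subtracted, while a spatial translation would contradict $\xi^r\to0$. By iteration, we may take $\xi\in\hat S^{-\beta'}$.

Now integrate by parts in the pairing of $f\in Z$ with $\cL_\xi\hat g$. The boundary term at infinity is $\cO(r^{\beta-\beta'})$ and vanishes. At $r=2$ the integrand is $f(\xi,\pa_v)=f_{vr}\xi^r$. This vanishes too, because $0=w_{vv}=-\mu'\xi^r$ there.
\end{proof}

\subsection{Solutions on Kerr--de~Sitter}\label{SsOut}

For a family $h$ and a vector field $v=(v^q,v^b)$, define the outer model operator
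\[
 \fL_\circ(h,v)=\pa_sP(g_\circ+sh,V_\circ+sv)\big|_{s=0,\ b=b_0}.
\]
Here $h$ and $v$ are functions of $q$, and $p$ enters only as a passive parameter. In this subsection, families are smooth on all of $\cP\times X$.

\begin{prop}[Solvability on the large black hole]\label{PropOut}
Let $f$ be a smooth family with $\dv_{g_0,V_0}f=0$. Then there exist smooth $h$, $v=(v^q,v^b)$ and $\lambda=\lambda(\bp)$ so that
\[
 \fL_\circ(h,v)=f,\qquad h=\lambda\,\pa_\omega\eta^\omega+\cO(r^2)\quad\text{at }x=0.
\]
If $f$ ranges over a bounded subset of $\cC^\infty(\cP\times X)$, then $(h,v,\lambda)$ can be chosen in a bounded set.
\end{prop}

\begin{proof}
For $q\in\cQ$, let $q(s)$, $\fg_q(s)$ and $\Psi_q$ be associated with the geodesic $\gamma_{q,b_0}$. Let $f_q$ be the tensor on $M$ with $\Psi_q^*f_q=f(q(t),p,x)$. It is conserved, and
\begin{equation}\label{EqEq}
 \fg_q(s)_*f_{q(s)}=f_q.
\end{equation}
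Conversely, tensors on $M$ with the property \eqref{EqEq} come from a family. Because the flow on $\cQ$ has a smooth period, all $q$-derivatives of $q(s)$ and $\fg_q(s)$ grow at most polynomially in $s$.

\step{Decomposition into pulses.} Let $\theta(t_*)$ be smooth, equal to $0$ for $t_*\le0$ and to $1$ for $t_*\ge1$. By Lemma~\ref{LemDiv}(2), there is $y_q$ supported in $|t_*|\le C$, with $C\ge1$ fixed, so that $f_q^+=\theta f_q-y_q$ is conserved. Put
\[
 f_q^0=-\pa_s\bigl(\fg_q(s)_*f^+_{q(s)}\bigr)\big|_{s=0}.
\]
This is conserved, and by \eqref{EqEq} it is supported in $|t_*|\le C$. On compact sets, $\fg_q(s)_*f^+_{q(s)}$ equals $f_q$ for $s\ll0$ and vanishes for $s\gg0$. Therefore
\begin{equation}\label{EqPulse}
 f_q=\int_\R\fg_q(s)_*f^0_{q(s)}\,\dd s.
\end{equation}

\step{Response to a pulse.} Let $\mathcal B$ be the Fr\'echet space of conserved tensors supported in $|t_*|\le C$. Let $\mathcal A$ be the Fr\'echet space of pairs $(\dot b,\tilde h)$ for which $\tilde h$ vanishes in $t_*\le-C$, all derivatives of $\tilde h$ are $\cO(e^{-ct_*})$, and $L(\theta g'(\dot b)+\tilde h)\in\mathcal B$.

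The map $\mathcal A\to\mathcal B$ so defined is onto. Indeed, given $f^0\in\mathcal B$, solve the linearized equation in harmonic gauge forward in time. The gauge condition propagates because $f^0$ is conserved, so we obtain a solution of $Lh=f^0$. Apply Theorem~\ref{ThmLS} on $t_*\ge C$, and subtract the Lie derivative of $\bar g$ along $\xi$, cut off to late times.

A surjection of Fr\'echet spaces induces a surjection $\cC^\infty(\cP;\mathcal A)\to\cC^\infty(\cP;\mathcal B)$, and compact sets lift to compact sets \cite[Chapters~43--45, 50]{Tre}. Bounded subsets of $\cC^\infty(\cP;\mathcal B)$ are relatively compact. We can thus choose $(\dot b(q),\tilde h_q)$, smooth in $\bp$ and in a bounded set, with $L(\theta g'(\dot b(q))+\tilde h_q)=f_q^0$.

\step{Superposition.} Let $t$ be the co-moving time function of $\gamma_{q,b_0}$ on $M$, and define
\[
 h_q=\int_\R\Bigl(\fg_q(s)_*\tilde h_{q(s)}+\bigl(\fg_q(s)_*\theta-1_{s<t}\bigr)\,g'(\dot b(q(s)))\Bigr)\dd s .
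\]
The second term has bounded support in $s$, locally on $M$. The first term vanishes for $s\gg0$ and decays exponentially as $s\to-\infty$, which beats the polynomial growth of $q$-derivatives. So $h_q$ is smooth in all variables. It satisfies \eqref{EqEq}, and hence defines a family $h_1$. By \eqref{EqPulse} and $Lg'=0$,
\begin{equation}\label{EqSup}
 Lh_q+L\bigl(g'(B)\bigr)=f_q,\qquad B=\int_0^t\dot b(q(s))\,\dd s.
\end{equation}

Put $H(v,k)=\pa_sG(V_\circ+sv,K_\circ+sk)$ at $s=0$, $b=b_0$. Along an integral curve of $V$, we have $P(G(V,K),V)=\Psi^*P(g_{b(t)})$. Differentiating this identity gives
\begin{equation}\label{EqH}
 \fL_\circ(H(v,k),v)=\Psi_q^*L\Bigl(g'\Bigl(\int_0^tv^b(q(s))\,\dd s\Bigr)\Bigr).
\end{equation}
With $v=(0,\dot b)$ and $h=h_1+H(v,0)$, equations \eqref{EqSup} and \eqref{EqH} give $\fL_\circ(h,v)=f$.

\step{Normalization at the worldline.} Consider the metric $g_0+sh$, the curve $x=0$ with its parameter $t$, and the frame obtained from $\pa_t,\pa_{x^i}$ by the Gram--Schmidt process. In the associated Fermi coordinates, this metric is $\eta^{\omega_s}+(a_s+A_s\cdot x)\dd t^2+\cO(r^2)$. By reflection symmetry, $A_s$ lies in the $(x^1,x^2)$-plane. Differentiating in $s$ and cutting off, we find a family of vector fields $\xi$ with
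\[
 h-\cL_\xi g_0=(a+A\cdot x)\,\dd t^2+\lambda\,\pa_\omega\eta^\omega+\cO(r^2).
\]
Subtracting $\cL_\xi g_0$ does not change $\fL_\circ(h,v)$.

By \eqref{EqH}, we may also add $(H(v',k),v')$ for any $k$ and any $v'$ with $v'^b=0$. The five components of $(v'^q,k)$ describe an arbitrary variation of the velocity of the curve $e_0(t)$ in the bundle of unit equatorial timelike vectors. So we can prescribe the variation of the velocity of its base point to be $-\frac12a'e_0$, and the variation of $\nabla_te_0$ to be $-\frac12A'^ie_i$, for any $a'\in\R$ and $A'\in\R^2$. Since $\pa_t\Psi=\dot\gamma+x^i\nabla_te_i+\cO(r^2)$, we then have
\[
 H(v',k)=(a'+A'\cdot x)\,\dd t^2+\lambda'\pa_\omega\eta^\omega+\cO(r^2)
\]
for some $\lambda'$. Take $a'=-a$ and $A'=-A$. All of these operations preserve bounded sets.
\end{proof}

\subsection{The linearization on the total gluing space}

Fix an admissible pair $(g,V)$, and let $\fL(u,v)=\pa_sP(g+su,V+sv)|_{s=0}$. We write $\hat L_\eps$ and $\hat g_\eps'$ for the linearized operator and the linearized Kerr family at $\hat g_\eps$. They treat $\bp$ as a passive parameter.

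\begin{lemma}[Accuracy of the linearization and of its models]\label{LemAcc}
Let $\delta\le\eps$.
\begin{enumerate}
\item For a $\delta$-increment $(u,v)$, we have $\fL(u,v)\in\delta r^{-1}S$ and
\[
 P(g+u,V+v)-P(g,V)-\fL(u,v)\in\delta^2\kappa^{-1}S.
\]
\item Let $u\in\delta r^\beta S$, and let $v$ have the single component $v^{\hat b}\in\delta\eps^\alpha S$. Then $\fL(u,0)\in\delta r^{\beta-2}S$, and near $x=0$,
\[
 \fL(u,0)-\hat L_\eps u\in\delta(r+\kappa)r^{\beta-2}S,\qquad \fL(0,v)-\hat L_\eps\bigl(t\hat g'_\eps(v^{\hat b})\bigr)\in\delta\kappa r^{\alpha-2}S.
\]
\item Let $(h,v,\lambda)$ be $\delta$ times a bounded set of triples of the form in Proposition~\ref{PropOut}. Put $u=h+\lambda\chi\pa_\omega(\hat g_{\hat b}^\omega-\eta^\omega)$. Then $(u,v)$ is a $\delta$-increment, and $\fL(u,v)-\fL_\circ(h,v)\in\delta\kappa r^{\alpha-2}S$.
\item The operator $\dv_{g,V}-\dv_{\hat g_\eps}$ maps $r^\beta S\to(r+\kappa)r^{\beta-1}S$ near $x=0$, and $\dv_{g,V}-\dv_{g_0,V_0}$ maps $r^\beta S\to(\kappa+\eps/r)r^{\beta-1}S$. If $(u,v)$ is a $\delta$-increment and $R=P(g,V)+\fL(u,v)$ lies in $\delta r^{\alpha-2}S$, then $\dv_{g,V}R\in\delta\kappa r^{\alpha-3}S$.
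\end{enumerate}
\end{lemma}

\begin{proof}
Schematically, $P(g,V)=A(g)\pa\pa g+B(g)\pa g\,\pa g+\Lambda g$, where $A,B$ are smooth and each $\pa$ is $\pa_x$ or $V$. A derivative $\pa_x$ costs a factor $r^{-1}$, while $V$ costs nothing. With $z=vg$,
\begin{equation}\label{EqT}
 \fL(0,v)=A(g)\bigl(\pa_xz+Vz+v(Vg)\bigr)+B(g)\,\pa g\cdot z.
\end{equation}

(1) Use $u\in\delta rS$, the bound \eqref{EqVg}, and $\pa g\in(1+\eps r^{-2})S$. The nonlinear terms in which $v$ differentiates $u$, $z$ or $Vg$ lie in $\delta^2\kappa^{-1}S$. All other nonlinear terms lie in $\delta^2S$.

(2) The statements about $u$ follow from \eqref{EqAdm}. For $v$, we have $z-\hat g'_\eps(v^{\hat b})\in\delta\eps^\alpha(r+\kappa)r^{-1}S$ and $v(Vg)\in\delta\eps S$. The $\pa_x$-terms of \eqref{EqT}, evaluated at $\hat g_\eps$, make up $\hat L_\eps(tz)$ at $t=0$. The difference therefore lies in $\delta\bigl(\eps^\alpha(r+\kappa)r^{-2}+\eps\bigr)S\subset\delta\kappa r^{\alpha-2}S$.

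(3) Write $h=h'+\lambda\chi\pa_\omega\eta^\omega$ with $h'\in\delta r^2S$. By \eqref{EqAdm}, $(\fL-\fL_\circ)(h',0)\in\delta(\kappa+\eps/r)S$. Next, $z$ differs from $z_0=(vg_\circ)|_{b=b_0}\in\delta rS$ by an element of $\delta(\kappa r+\eps)S$. Also $v(Vg-V_\circ g_\circ)\in\delta\eps\kappa^{-1}S$. So \eqref{EqT} gives $(\fL-\fL_\circ)(0,v)\in\delta(\kappa+\eps/r)S$. This space is contained in $\delta\kappa r^{\alpha-2}S$.

It remains to consider
\[
 R'=\fL(\lambda\chi\pa_\omega\hat g_{\hat b}^\omega,0)-\fL_\circ(\lambda\chi\pa_\omega\eta^\omega,0).
\]
By \eqref{EqAdm}, $R'\in\delta(\kappa+\eps r^{-2})S$, which suffices where $r\ge\eps^{1/2}$. On the other hand, $\pa_\omega\hat g_{\hat b}^\omega\in rS$ solves the stationary linearized vacuum equation at $\hat g_{\hat b}^\omega$, and $g-\hat g_{\hat b}^\omega\in r^2S$. Hence $R'\in\delta S$ as well. This suffices where $r\le\eps^{1/2}$, since $\kappa r^{\alpha-2}\ge1$ there.

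(4) The first two claims follow from \eqref{EqAdm}. For the last, apply \eqref{EqBi} to $(g+u,V+v)$ and use (1). Replacing $(g+u,V+v)$ by $(g,V)$ in the divergence changes the result by an element of $\delta^2\kappa^{-1}r^{\alpha-2}S$. Finally, $\delta\kappa^{-1}\le\kappa$.
\end{proof}

\section{Gluing construction}\label{SG}

\begin{thm}[Main result, detailed version]\label{ThmG}
There exists an admissible pair $(g,V)$ with $P(g,V)\in\eps^NS$ for all $N$.
\end{thm}

The theorem follows from repeated use of the next result.

\begin{prop}[Iteration step]\label{PropIt}
Suppose that $(g,V)$ is admissible and $P(g,V)\in\delta r^{\alpha-2}S$, where $\delta\le\eps$. Then there is a $\delta$-increment $(u,v)$ with $P(g+u,V+v)\in\delta\kappa^{1/4}r^{\alpha-2}S$.
\end{prop}

\begin{proof}
By Lemma~\ref{LemAcc}(1), it suffices to arrange this bound for $P(g,V)+\fL(u,v)$. We use Lemma~\ref{LemDiv}(1) and Proposition~\ref{PropIn} after the rescaling $x\mapsto x/\eps$. In rescaled form, the proposition solves $\hat L_\eps(u+t\hat g_\eps'(\dot b))=f$ for conserved $f\in\delta r^{\beta-2}S$, with $u\in\delta r^\beta S$ and $\dot b\in\delta\eps^\beta S$.

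\step{Solving away near the small black hole.} We construct $u_j\in\delta r^{\alpha+j}S$ and $v=v^{\hat b}\in\delta\eps^\alpha S$ so that
\begin{equation}\label{EqRj}
 R_j:=P(g,V)+\fL\Bigl(\sum_{i<j}u_i,\,v\Bigr)\in\delta(r^j+\kappa)r^{\alpha-2}S .
\end{equation}
For $j=0$ we omit $v$, and \eqref{EqRj} is the hypothesis. Terms of size $\delta$ which are supported away from $x=0$ lie in $\delta r^\infty S$ and may be ignored.

Given $R_j$, write $R_j=F+F'$ modulo such terms. Here $F\in\delta r^{\alpha-2+j}S$ is supported in the Fermi chart, and $F'\in\delta\kappa r^{\alpha-2}S$. We regard $F$ as a tensor on all of $\{|x|\ge2\eps\}\subset\R^3$. Lemma~\ref{LemAcc}(4) gives
\[
 \dv_{\hat g_\eps}F\in\delta r^{\alpha-3+j}S\ \cap\ \delta(r^{j+1}+\kappa)r^{\alpha-3}S.
\]
The right inverse in Lemma~\ref{LemDiv}(1) is the same for all weights. It therefore produces
\[
 y\in\delta r^{\alpha-2+j}S\ \cap\ \delta(r^{j+1}+\kappa)r^{\alpha-2}S
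\]
for which $F-y$ is conserved. Apply Proposition~\ref{PropIn} with $\beta=\alpha+j$ and $f=y-F$, and let $u_j$ be $\chi$ times the resulting tensor. For $j=0$, let $v^{\hat b}$ be the resulting $\dot b$. For $j\ge1$ we discard $\dot b$, because
\[
 \hat L_\eps(t\hat g_\eps'(\dot b))\in\delta\eps^{\alpha+1}r^{-2}S\subset\delta\kappa r^{\alpha-2}S.
\]
Lemma~\ref{LemAcc}(2) now gives \eqref{EqRj} for $j+1$.

By Borel's lemma, there is $u$ with $u-\sum_{i<j}u_i\in\delta r^{\alpha+j}S$ for all $j$. Then
\begin{equation}\label{EqR}
 R:=P(g,V)+\fL(u,v)\in\delta(r^N+\kappa r^{\alpha-2})S\qquad\text{for every }N.
\end{equation}

\step{Extraction of a smooth source.} Let $C_N$ bound the first $N$ seminorms of $R$ in the space \eqref{EqR}. Choose $N(\eps)\to\infty$ so slowly that $2^{N(\eps)}C_{N(\eps)}\le\kappa^{-1/2}$ and $\rho:=\kappa^{1/N(\eps)}\to0$. Let $F$ be the product of $R$ with a function of $r/\rho$ which vanishes for $r\le\rho$ and equals $1$ for $r\ge2\rho$.

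For any fixed $N$ and small $\eps$, we have $\kappa r^{\alpha-2}\le r^N$ on $r\ge\rho$. On $r\le2\rho$ we have $r^{N(\eps)}\le2^{N(\eps)}\kappa$. Therefore
\[
 F\in\delta r^\infty S,\qquad R-F\in\delta\kappa^{1/2}r^{\alpha-2}S.
\]
By Lemma~\ref{LemAcc}(4), $\dv_{g_0,V_0}F$ lies in $\delta\kappa^{1/2}r^{\alpha-3}S$. It also lies in $\delta r^\infty S$. Taking geometric means of these bounds shows that it lies in $\delta\kappa^{1/4}r^\infty S$. After extension by zero to $r\le2\eps$, both $\delta^{-1}F$ and $\delta^{-1}\kappa^{-1/4}\dv_{g_0,V_0}F$ are thus bounded in $\cC^\infty(\cP\times X)$.

\step{Solving away on the large black hole.} The right inverse in Lemma~\ref{LemDiv}(2) commutes with $\G$, so it acts on families via \eqref{EqEq}. It gives $y$, of size $\delta\kappa^{1/4}$ in $\cC^\infty$, with $\dv_{g_0,V_0}(F-y)=0$. Apply Proposition~\ref{PropOut} to $y-F$, and let $(u',v')$ be the increment from Lemma~\ref{LemAcc}(3). Then
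\[
 R+\fL(u',v')\in(R-F)+y+\delta\kappa r^{\alpha-2}S\subset\delta\kappa^{1/4}r^{\alpha-2}S.
\]
So $(u+u',v+v')$ is the required increment.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmG}]
Start from Lemma~\ref{LemNaive}, and apply Proposition~\ref{PropIt} with $\delta_n=\eps^{1+n/16}$, $n=0,1,\dots$. Sum the increments asymptotically, using cutoffs in $\eps$. The sum $(g,V)$ differs from the $n$-th iterate by a $\delta_n$-increment. By Lemma~\ref{LemAcc}(1), $P(g,V)\in\delta_nr^{-1}S$ for all $n$. Since $r\ge2\eps$, this proves the claim.
\end{proof}

We extend $g-\hat g_{\hat b}^\omega$ across $r=2\eps$ by Seeley extension in $r/\eps$; this preserves all bounds. The Taylor coefficients of $P(g,V)$ at $r/\eps=2$ are $\cO(\eps^\infty)$. By Taylor's theorem, $P(g,V)=\cO(\eps^\infty)$ then holds, with all derivatives, in the larger region $r\ge2\eps(1-\eps^{1/2})$.

\section{Application: radiation reaction}\label{SRad}

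\subsection{The flux of a point mass}

Let $q\in\cQ$, and let $\mathsf S_q\in\G$ be the isometry which advances $\gamma=\gamma_{q,b_0}$ by one period. In this subsection, `periodic' means invariant under $\mathsf S_q$.

\begin{definition}[Point mass solutions]
A \emph{point mass solution} for $q$ is a periodic solution $h$ of $Lh=0$, smooth on $M\setminus\gamma$, so that $h-\frac2r(\dd t+\dd r)^2$ is bounded near $\gamma$ together with all its derivatives along $\pa_t$ and $r\pa_x$.
\end{definition}

When $h$ is paired with a test tensor, only the leading term contributes to the boundary integral at $r\to0$. Hence, as distributions on $M$,
\begin{equation}\label{EqPP}
 Lh=8\pi T,\qquad T=\int\dot\gamma\otimes\dot\gamma\,\delta_{\gamma(t)}\,\dd t.
\end{equation}

For a symmetric tensor $\Theta$ and $Y\in\Lie\G$, define functions of $t_*$ by
\[
 \Pi_Y(\Theta)=\int_{\varrho_-\le\varrho\le\varrho_+}\Theta(Y,n)\,\dd\mathrm{vol},\qquad \Phi_Y(\Theta)=\sum_\pm\int_{\varrho=\varrho_\pm}\Theta(Y,\ell)\,\dd A .
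\]
Here $n$ is the future unit normal of the slice, and $\ell$ is the horizon generator with $\ell t_*=1$. If $\Theta$ is conserved, then $\frac{\dd}{\dd t_*}\Pi_Y(\Theta)=-\Phi_Y(\Theta)$. Writing $\langle\cdot\rangle$ for the mean over $t_*$, we define
\[
 \cF_Y(h)=-\frac1{8\pi}\bigl\langle\Phi_Y(P^{(2)}(h))\bigr\rangle,\qquad P^{(2)}(h)=\tfrac12\pa_s^2P(\bar g+sh)|_{s=0}.
\]
We write $\cF_E$ and $\cF_J$ for the cases $Y=\pa_{t_*}$ and $Y=-\pa_\phi$.

\begin{lemma}[Well-definedness of the flux]\label{LemFl}
All point mass solutions for $q$ have the same flux $\cF_Y$.
\end{lemma}

\begin{proof}
We begin with two properties of the quadratic form $\cF_Y$ on periodic solutions defined near the horizons.

(a) By \eqref{EqCh}, we may compute $\cF_Y(h)$ from any periodic family $\bar g+sh+\cO(s^2)$. Its image under $P$ is $\cO(s^2)$, and the leading coefficient is unchanged if we pull back by the time $s$ flow of a periodic vector field $\xi$. So $\cF_Y(h+\cL_\xi\bar g)=\cF_Y(h)$.

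(b) If $\cL_Yh=0$, then $\cF_Y(h)=0$. Indeed, $Y$ is a Killing field of $g_s=\bar g+sh$. By Komar's identity, $\Ric(g_s)(Y,\cdot)$ is the divergence of a periodic 2-form, so its mean flux through a cylinder $\varrho=\mathrm{const}$ vanishes. The rest of $P(g_s)(Y,\cdot)$ is a multiple of $Y$, which is tangent to the cylinder.

Let $h'$ be the difference of two point mass solutions. It is conormal to $\gamma$, and $Lh'=0$ on $M$ by \eqref{EqPP}. Wave operators are elliptic on the conormal bundle of the timelike curve $\gamma$. So there is a periodic conormal vector field $\xi'$, supported near $\gamma$, for which the harmonic gauge 1-form of $h''=h'-\cL_{\xi'}\bar g$ is smooth. Then $h''$ solves a wave equation with smooth source. Being conormal, it is smooth.

Apply Theorem~\ref{ThmLS} to $h''$, and translate by large powers of $\mathsf S_q$. This shows that for some $\dot b$, the tensor $h''-g'(\dot b)$ is a limit of Lie derivatives of $\bar g$ on every compact slab. The Killing operator is of finite type and has closed range, so $h''=g'(\dot b)+\cL_\xi\bar g$. The vector field $\mathsf S_q^*\xi-\xi$ is Killing and reflection invariant, so it lies in $\Lie\G$. Hence $\xi=\xi_0+t_*Y'$, with $\xi_0$ periodic and $Y'\in\Lie\G$.

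By (a), it remains to show that $\cF_Y(h+h_1)=\cF_Y(h)$ for the $\G$-invariant solution $h_1=g'(\dot b)+\cL_{t_*Y'}\bar g$. The polarization of $\cF_Y$ is $\G$-invariant. In the cross term we may therefore replace $h$ by its average over the compact group $\G/\langle\mathsf S_q\rangle$. The cross term and $\cF_Y(h_1)$ then vanish by (b).
\end{proof}

\subsection{Masses and spins}

Let $(g,V)$ be as in Theorem~\ref{ThmG}. Let $\bp(t)$ be an integral curve of $V$ with $p(0)=0$. We consider it for $0\le t\le C/\eps$, for as long as it stays in $\cP$. Define $\Psi$ by \eqref{EqPsi}, with $\dot\fg=K_\circ(\bp)$, and put
\[
 g_\eps=\Psi_*\bigl(g(\bp(t),x)\bigr),\qquad \cC_\eps=\Psi(\{x=0\}).
\]
Since $G(V,K_\circ)-g_\circ\in\eps S$, we have
\begin{equation}\label{EqW}
 g_\eps=g_{b(t)}+\Psi_*\bigl(g-G(V,K_\circ)\bigr),\qquad g-G(V,K_\circ)\in(\eps/r)S.
\end{equation}

\begin{lemma}[Control of the black hole parameters]\label{LemPar}
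We have $|b(t)-b_0|\lesssim\eps$ and $|\hat b(t)-(\eps,0)|\lesssim\eps^3$. In particular, $\bp(t)$ can leave $\cP$ only through $\pa\cQ$.
\end{lemma}

\begin{proof}
Work near the event horizon of $\bar g$. Let $w=g_\eps-\bar g$ and $d=|b(t)-b_0|$. By \eqref{EqW}, $w=(g_{b(t)}-\bar g)+\cO(\eps)$, and all time derivatives of $b$ are $\cO(\eps)$.

Since $P(g_\eps)=\cO(\eps^\infty)$, the tensor $-Lw$ equals the nonlinear part of $P(\bar g+w)$ up to this error. That part differs by $\cO(\eps(d+\eps))$ from the nonlinear part of $P(g_b)$, with $b$ frozen at $b(t)$. As $P(g_b)=0$, the latter equals $-L(g_b-\bar g)$, which has no flux by \S\ref{SsCh}. So \eqref{EqCh} gives
\[
 \Bigl|\frac{\dd}{\dd t_*}Q(w)\Bigr|\lesssim\eps(d+\eps).
\]
We have $|Q(w)|\lesssim\eps$ initially, and $d\lesssim|Q(w)|+\eps$ by \eqref{EqNd}. Gr\"onwall's inequality gives $d\lesssim\eps$ for $t\le C/\eps$.

For the small black hole, undo the rotation $\omega(t)$ and divide $(t,x)$ by $\eps$. On a fixed shell, the rescaled metric is $\hat g_{\hat b(t)/\eps}+\cO(\eps^2)$ by \eqref{EqAdm}. The derivatives of $\hat b/\eps$ in rescaled time are $\cO(\eps^{1+\alpha})\subset\cO(\eps^2)$. The cosmological constant becomes $\eps^2\Lambda$, and $\hat g(Y,\cdot)$ has no flux through a cylinder. The argument above therefore applies with $\eps^2$ in place of $\eps$, for rescaled times up to $C/\eps^2$. It gives $|\hat b/\eps-(1,0)|\lesssim\eps^2$.
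\end{proof}

It follows that $V(\bp(t))=V_0+\cO(\eps)$ in the $q$-components. So $E(q(t))$ and $J(q(t))$ change at a rate $\cO(\eps)$, and $p(t)\to0$ uniformly as $\eps\to0$.

\begin{lemma}[The first order field]\label{LemLim}
Every $q\in\cQ$ has a point mass solution, and $\cF=(\cF_E,\cF_J)$ is a smooth function of $(E,J)$. Moreover, let $\eps_i\to0$, and let $t_i$ be times with $q(t_i)\to q$. Translate by $\G$ so that $\cC_{\eps_i}(t_i)$ lies at $t_*=\phi=0$. Then a subsequence of $(g_{\eps_i}-\bar g)/\eps_i$ converges, smoothly away from $\gamma_{q,b_0}$, to a point mass solution for $q$.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, we can pass to a subsequence along which $(g-G(V,K_\circ))/\eps$ and $V^b/\eps$ converge smoothly, on compact subsets of $\cP\times(X\setminus\{0\})$. Let $h_1(q,x)$ and $B_1(q)$ be the limits at $p=0$, and set
\[
 h_q=(\Psi_q)_*h_1(q(t),x)+g'(B(t)),\qquad B(t)=\int_0^tB_1(q(s))\,\dd s .
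\]

Let $q$ be an interior point of $\cQ$. The integral curve starting at $(q,0)$ exists for a time $\gtrsim\eps^{-1}$. By \eqref{EqW}, $h_q$ is the limit of $(g_\eps-\bar g)/\eps$ along it, and so $Lh_q=0$ away from $\gamma$. Lemma~\ref{LemPar} shows that $B$ is bounded for $t\ge0$. Since $\dot B$ is periodic, so is $B$. The required behavior at $\gamma$ follows from the form of $g^{(0)}$ and from $\hat b/\eps\to(1,0)$. Thus $h_q$ is a point mass solution, and by continuity this holds for all $q\in\cQ$.

The solution $h_q$ is smooth in $q$. By Lemma~\ref{LemFl}, $\cF$ is then a smooth function on $\cQ$ which is constant along orbits. The minima of $E$ are nondegenerate, so it is a smooth function of $(E,J)$, including at circular orbits.

Finally, for general $t_i$ we may assume that $(b(t_i)-b_0)/\eps_i\to\dot b$. The limit is then $h_q+g'(\dot b)$, which is again a point mass solution.
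\end{proof}

\subsection{The balance law}

\begin{proof}[Proof of Theorem~\ref{ThmI}]
Choose $q(0)$ on the orbit with parameters $(E(0),J(0))$, and define $g_\eps$ and $\cC_\eps$ as above. We verify the conclusions for as long as $\bp(t)\in\cP$ and $t\le C/\eps$, and then show that this covers $0\le t_*\le\tau_0/\eps$.

Statement (1) is Theorem~\ref{ThmG}. Statement (2) follows from \eqref{EqW} and Lemma~\ref{LemPar}. Statement (3) follows from \eqref{EqAdm} and Lemma~\ref{LemPar}, once the rotation $\omega(t)$ is undone. Since $V^q=V_0+\cO(\eps)$ with all derivatives, $\cC_\eps$ has acceleration $\cO(\eps)$. Its energy and angular momentum are those of $q(t)$, up to $\cO(\eps)$.

Let $w=g_\eps-\bar g$. Let $\chi_1(x)$ vanish near $x=0$ and equal $1$ outside the Fermi chart. The tensor $\Theta=L(\chi_1w)/8\pi$ is smooth and conserved on $M$. On the horizons, $8\pi\Theta=-P^{(2)}(w)+\cO(\eps^3)$. Therefore
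\begin{equation}\label{EqPi}
 \frac{\dd}{\dd t_*}\frac{\Pi_Y(\Theta)}{\eps}=\frac{\eps}{8\pi}\Phi_Y\bigl(P^{(2)}(w/\eps)\bigr)+\cO(\eps^2).
\end{equation}

Consider a limit $h$ of $w/\eps$ as in Lemma~\ref{LemLim}. The distribution $(1-\chi_1)h$ is supported away from the horizons. So $\Pi_Y(L((1-\chi_1)h))$ is constant in time; cutting off in $t_*$ shows that the constant is zero. By \eqref{EqPP}, $\Pi_Y(\Theta)/\eps$ thus converges to $\Pi_Y(T)=-\bar g(Y,\dot\gamma)$. Every sequence has such a subsequence. Hence, uniformly in time,
\[
 \eps^{-1}\bigl(\Pi_{\pa_{t_*}}(\Theta),\Pi_{-\pa_\phi}(\Theta)\bigr)=(E,J)(q(t))+o(1).
\]

The same compactness argument, together with Lemma~\ref{LemFl}, evaluates the average of the right hand side of \eqref{EqPi} over an interval of fixed length $T_0$. It equals
\[
 -\eps\bigl(\cF_Y(q(t))+\cO(T_0^{-1})+o(1)\bigr),
\]
again uniformly in time. Sum over consecutive intervals, let $\eps\to0$, and then let $T_0\to\infty$. Writing $I_\eps(\tau)$ for the value of $(E,J)(q)$ at $t_*=\tau/\eps$, we obtain
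\[
 I_\eps(\tau)=I_\eps(0)-\int_0^\tau\cF(I_\eps(\tau'))\,\dd\tau'+o(1).
\]
Since $\cF$ is Lipschitz, Gr\"onwall's inequality shows that $I_\eps(\tau)-(E,J)(\tau)\to0$ uniformly. The limiting orbits lie in the interior of $\cQ$. So for small $\eps$, the curve $\bp(t)$ stays in $\cP$ on an interval which covers the slab $0\le t_*\le\tau_0/\eps$. This proves (4), and with it the theorem.
\end{proof}

\subsection{Decay of the orbit}

\begin{proof}[Proof of Theorem~\ref{ThmPos}]
Let $\fa_0=0$, and let $h$ be a point mass solution.

\step{The flux is nonnegative.} On each horizon, $\ell=\pa_{t_*}$ and $\nabla_\ell\ell=\varkappa\ell$ with $\varkappa>0$. We have $(\cL_\xi\bar g)(\ell,\ell)=2(\ell-\varkappa)\bar g(\xi,\ell)$, and $\ell-\varkappa$ is invertible on periodic functions. By (a) in the proof of Lemma~\ref{LemFl}, we may thus assume that $h(\ell,\ell)=0$. We may then choose a periodic family $g_s=\bar g+sh+\cO(s^2)$ for which both horizons are null.

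Normalize the generator $\ell_s$ by $\ell_st_*=1$. The Raychaudhuri equation reads
\[
 P(g_s)(\ell_s,\ell_s)=\varkappa_s\theta_s-\ell_s\theta_s-\tfrac12\theta_s^2-|\sigma_s|^2 .
\]
At first order in $s$ it gives $(\varkappa-\ell)\pa_s\theta_s|_{s=0}=0$, so $\theta_s=\cO(s^2)$. The integral of $\theta_s$ over a cross section is the time derivative of its area, which is periodic. So at second order, the terms involving $\theta_s$ have mean zero. With $\sigma=\pa_s\sigma_s|_{s=0}$, we recover the formula of \cite{HH}:
\[
 \cF_E=\frac1{8\pi}\sum_\pm\Bigl\langle\int_{\varrho=\varrho_\pm}|\sigma|^2\,\dd A\Bigr\rangle .
\]

\step{The flux is nonzero.} Suppose that $\sigma=0$ on the event horizon. Let $\Psi_0$ be the linearized extreme Weyl scalar for the principal null direction tangent to this horizon, in a frame which is regular there. It is gauge invariant. On the horizon it is a multiple of $(\ell-\varkappa)\sigma$, so it vanishes there.

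Let $\varrho_{\min}$ be the periastron radius. In $\varrho<\varrho_{\min}$, the scalar $\Psi_0$ solves the separable Teukolsky equation \cite{Teu,Kha}. Being periodic, it is a sum of spin-weighted spherical harmonics with real frequencies $\nu$. The radial equation has a regular singular point at $\varrho_-$, with exponents $0$ and a number of imaginary part $\pm\nu/\varkappa$. For $\nu\ne0$, a smooth solution which vanishes at $\varrho_-$ therefore vanishes identically. So $\Psi_0$ is independent of $t_*$ in $\varrho_-<\varrho<\varrho_{\min}$.

Now approach a periastron event on $\gamma$ along a spatial direction $e$ which points into this region. The linearized Weyl tensor is $r^{-3}W(e)+\cO(r^{-2})$, where $W(e)\neq0$ is of type D with principal null directions $e_0\pm e$. For generic $e$, it follows that $|\Psi_0|\to\infty$. At a slightly later time, however, the particle has moved on, and $\Psi_0$ is bounded near the same spatial point. This contradicts its time independence. Hence $\cF_E>0$.

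\step{Circular orbits.} For a circular orbit with angular velocity $\Omega$, the solution $h_q$ from Lemma~\ref{LemLim} is invariant under $Y=\pa_{t_*}+\Omega\pa_\phi$. By (b) in the proof of Lemma~\ref{LemFl}, $\cF_E=\Omega\cF_J$. Along the curve of circular orbits, $\dd E=\Omega\,\dd J$. So \eqref{EqBal} is tangent to this curve. Among stable circular orbits, $E$ increases with the radius, and $\cF_E$ is bounded below on compact sets. Every smaller stable radius is therefore reached at a finite value of $\tau$.
\end{proof}

\end{document}
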